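\documentclass[12pt]{amsart}
\usepackage{amssymb,times,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Expanding foliations and linear deformations to contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53D35, 57R17, 57R30; Secondary 53D10, 57R57}

\begin{abstract}
We prove that a taut codimension one foliation with expanding holonomy on a closed manifold of dimension at least five can be deformed linearly to a contact structure if and only if its tangent bundle admits a complex structure. The deformation comes from a leafwise locally conformally symplectic form, which is assembled from contact pairs. It follows that in these dimensions every overtwisted contact structure is a linear deformation of a minimal foliation. We also show that the expansion hypothesis cannot be omitted, so that the three-dimensional criterion of Eliashberg and Thurston fails in dimension five.
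\end{abstract}

\maketitle

\section{Introduction}

{\it Linear deformations} of foliations to contact structures go back to Eliashberg and Thurston~\cite{ET}. If a foliation $\FF$ of a $(2n+1)$-manifold is defined by a one-form $\tau$, such a deformation is a family $\tau+\varepsilon\lambda$ which satisfies the contact condition to the lowest possible order in $\varepsilon$. On a closed three-manifold it exists as soon as every minimal set of $\FF$ contains a loop with non-trivial linear holonomy~\cite[Theorem~2.1.2]{ET}.

In higher dimensions a linear deformation amounts to an exact {\it locally conformally symplectic}, or lcs, form on the leaves, whose Lee form represents the linear holonomy. Bertelson and Meigniez~\cite[Theorem~C]{BM} constructed such forms for a large class of taut foliations on manifolds with boundary. They need every leaf to reach a concave overtwisted boundary, and they point out that their construction does not appear to produce deformations on closed manifolds. Particular closed examples were obtained from round connected sums by Gironella and Toussaint~\cite{GT}. More recently, obstructions to contact approximations compatible with a given leafwise symplectic structure have been studied in~\cite{GY}, building on~\cite{CG}.

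In this paper we solve the existence problem on closed manifolds of dimension at least five for all taut foliations that are {\it expanding}, meaning that from every point there are leafwise paths with arbitrarily large linear holonomy. For these the only obstruction is the existence of a complex structure on $T\FF$, and every homotopy class of such structures is realized (Theorem~\ref{t:main}). As a consequence, every overtwisted contact structure in these dimensions is a linear deformation of a foliation with dense leaves (Theorem~\ref{t:ot}). The expansion hypothesis reflects a rigidity which is absent in dimension three. We show that a flat projective circle bundle with non-elementary holonomy over a blown-up almost complex four-manifold has a linear deformation if and only if it is expanding (Theorem~\ref{t:sharp}).

Our starting point is the observation of Bande and Kotschick~\cite{BK} that a generalized contact pair, such as the suspension of a contactomorphism, yields an lcs form once its closed one-form is multiplied by a large constant. Following the outline of~\cite{BM}, we combine this with theorems of Borman, Eliashberg and Murphy~\cite{BEM,EM} to construct a leafwise lcs form with overtwisted conical singularities along closed transversals. The new step is the removal of these singularities. We cancel each cone against a piece of another cone on the same leaf, in the manner of an infinite swindle. Expansion of the holonomy ensures that all the cancellations have disjoint supports.

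\section{Definitions and background}\label{s:back}

Throughout, $n\geq 2$, all objects are smooth, and contact structures and codimension one foliations are cooriented.

\subsection{Contact pairs and lcs forms}

Let $\theta$ be a closed one-form on an oriented $2n$-manifold, and put $d_\theta\lambda=d\lambda+\lambda\wedge\theta$. A one-form $\lambda$ is {\it $\theta$-Liouville} if $(d_\theta\lambda)^n>0$. Then $d_\theta\lambda$ is an lcs form with Lee form $\theta$, and the Liouville field $Z$ is defined by $i_Zd_\theta\lambda=\lambda$. For any one-form $\beta$, the top-degree form $\beta\wedge\lambda\wedge(d\lambda)^{n-1}$ has the sign of $\beta(Z)$.

Following~\cite{BK}, we call $(\lambda,\beta)$ a {\it generalized contact pair} if $\beta$ is closed and $\beta\wedge\lambda\wedge(d\lambda)^{n-1}>0$. This only requires $\lambda$ to be a positive contact form on the leaves of $\ker\beta$. We need~\cite[Proposition~3.2]{BK} in the following relative and foliated form; compare also~\cite[Section~2]{BM}.

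\begin{lemma}\label{l:pair}
Let $\lambda$, $\theta$, $\beta$ be leafwise one-forms on a compact manifold, possibly with corners, foliated by oriented $2n$-dimensional leaves, with $\theta$ and $\beta$ closed. Assume that $\beta\wedge\lambda\wedge(d\lambda)^{n-1}\geq 0$, and that $(d_\theta\lambda)^n>0$ wherever equality holds. Then $\lambda$ is leafwise $(\theta-c\beta)$-Liouville for all large $c$. If $\beta=df$, then $e^{cf}\lambda$ is leafwise $\theta$-Liouville for all large $c$.
\end{lemma}
\begin{proof}
We have $d_{\theta-c\beta}\lambda=d_\theta\lambda+c\beta\wedge\lambda$, and so
$$
(d_{\theta-c\beta}\lambda)^n=(d_\theta\lambda)^n+nc\,\beta\wedge\lambda\wedge(d\lambda)^{n-1} \ .
$$
The first claim follows by compactness, and the second from $d_\theta(e^{cf}\lambda)=e^{cf}d_{\theta-c\,df}\lambda$.
\end{proof}

An {\it almost contact structure} on an oriented $(2n-1)$-manifold is a pair $(\alpha,\varpi)$ with $\alpha\wedge\varpi^{n-1}>0$. After the choice of a transverse vector field, the formula $\beta\wedge\alpha+\varpi$ identifies such pairs on $\ker\beta$ with positive non-degenerate two-forms on the ambient manifold. Note that $\varpi$ determines $\alpha$ up to a convex choice. Recall also that the space of positive non-degenerate two-forms on $\R^{2n}$ is homotopy equivalent to $SO(2n)/U(n)$, which is simply connected.

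\subsection{Linear deformations and holonomy}

Let $\FF=\ker\tau$ be a foliation of a closed connected manifold $M$ of dimension $2n+1$, and write $d\tau=\theta\wedge\tau$. Then $\theta$ is closed along the leaves, and for every one-form $\lambda$ we have
$$
(\tau+\varepsilon\lambda)\wedge(d\tau+\varepsilon\, d\lambda)^n=\varepsilon^n\,\tau\wedge(d_\theta\lambda)^n+\varepsilon^{n+1}\lambda\wedge(d\lambda)^n \ .
$$
\begin{definition}\label{d:linear}
The family $\tau+\varepsilon\lambda$ is a {\it linear deformation} of $\FF$ if $\tau\wedge(d_\theta\lambda)^n$ is a volume form. In this case the restriction of $\lambda$ to $T\FF$ is called a {\it leafwise Liouville form}.
\end{definition}
For small $\varepsilon>0$ the kernel of $\tau+\varepsilon\lambda$ is then a contact structure. By Gray stability its isotopy class depends only on the restriction of $\lambda$ to $T\FF$. On this kernel $d\tau+\varepsilon\, d\lambda=\varepsilon\, d_\theta\lambda$, so its almost contact class is that of $(T\FF,d_\theta\lambda)$.

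If $\tau$ is multiplied by a positive function, then $\lambda$ has to be multiplied by the same function. Thus $\lambda$ is intrinsically a leafwise form with values in the normal bundle of $\FF$, which is flat along the leaves. If $\nu$ is a local positive parallel section, then $\mu\otimes\nu$ is leafwise Liouville exactly if $d\mu$ is symplectic on the leaves. Parallel transport along a leafwise path $\gamma$ multiplies $\tau(\nu)$ by $\exp\int_\gamma\theta$.

\begin{definition}
The foliation $\FF$ is {\it expanding} if for every $p\in M$ the integrals of $\theta$ over leafwise paths starting at $p$ are unbounded above.
\end{definition}
This does not depend on $\tau$. As usual, $\FF$ is {\it taut} if every leaf meets a closed transversal or, equivalently, if any two points are joined by a positive transversal. It is {\it minimal} if all leaves are dense. Minimal foliations are taut.

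\begin{example}\label{ex:proj}
Suspend a homomorphism $\pi_1(X)\to PSL_2(\R)$ with image $\Gamma$ to a foliated circle bundle over a compact manifold $X$. The fibers are closed transversals. If $\Gamma$ is dense or a cocompact lattice, then the foliation is expanding. Indeed, for $x\in S^1$ we have $\vert g'(x)\vert=P(g^{-1}(0),x)$, where $P$ is the Poisson kernel of the disc, and $g^{-1}(0)$ can be chosen within bounded hyperbolic distance of any point on the ray from $0$ to $x$.
\end{example}

The next lemma is a standard closing argument.
\begin{lemma}\label{l:exp}
Let $\FF$ be expanding, and let $C$ be a finite disjoint union of closed transversals meeting every leaf, with a length parameter $t$.
\begin{enumerate}
\item For every $\Lambda$, each point of $C$ has a neighborhood in $C$ on which there is a holonomy embedding $g$ into $C$ with $g'>\Lambda$.
\item The closure of every leaf contains a leafwise loop $\gamma$ with $\int_\gamma\theta<0$.
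\end{enumerate}
\end{lemma}
\begin{proof}
By compactness, every point is joined to $C$ by a leafwise path of uniformly bounded length. This implies (1). For (2), take $\Lambda=2$ and choose $\delta>0$ so that the closed $\delta$-neighborhood of any point of $C$ carries a map as in (1). Starting on the given leaf and applying these maps successively, we get points $t_0,t_1,\ldots$ in $C$. Choose $k<l$ with $\vert t_k-t_l\vert<\delta/2$. The composition of the inverse maps contracts the $\delta$-neighborhood of $t_l$ into the $\delta/2$-neighborhood of $t_k$, and therefore into itself. Its fixed point lies in the closure of the leaf, and the derivative there is less than $1$.
\end{proof}

\subsection{Overtwisted contact structures}

Let $\GG$ be a foliation with $(2n-1)$-dimensional leaves on a manifold $V$, and let $A\subset V$ be closed. An {\it overtwisted basis} for a leafwise almost contact structure on $V\setminus A$ is a finite collection of disjoint embeddings $D_i\times B\to V\setminus A$ with the following properties. The $D_i$ are compact manifolds, possibly with boundary, of dimension equal to the codimension of $\GG$; on each $\{d\}\times B$ we have a contact embedding of an overtwisted ball $B$ into a leaf; and every leaf of $\GG\vert_{V\setminus A}$ meets one of the images. The case of a single leaf is allowed.

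\begin{theorem}[\cite{BEM}]\label{t:BEM}
\begin{enumerate}
\item An almost contact structure on $V$ which is contact near $A$, with $V\setminus A$ connected, is homotopic relative to $A$ to a contact structure that is overtwisted on $V\setminus A$. On a closed connected manifold, overtwisted contact structures in the same almost contact class are isotopic.
\item An open ball with any contact structure embeds into any overtwisted manifold of the same dimension.
\item Fix a leafwise contact structure near $A$ and an overtwisted basis on $V\setminus A$. The inclusion of the leafwise contact structures with these data into the leafwise almost contact structures with these data is a weak homotopy equivalence.
\end{enumerate}
\end{theorem}

On $\R^3\times\R^{2k}$, with cylindrical coordinates on the first factor, consider
$$
\alpha_{ot}=\cos\rho\, dz+\rho\sin\rho\, d\phi+\lambda_w \ ,
$$
where $\lambda_w$ is the radial Liouville form in the variable $w\in\R^{2k}$. By Casals, Murphy and Presas~\cite{CMP}, this form is overtwisted on $U\times\R^{2k}$ for every overtwisted open set $U\subset\R^3$. We record two consequences. In the first one it is essential that the bound does not depend on $N$.

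\begin{lemma}\label{l:pack}
Let $(E,\alpha_0)$ be an overtwisted $(2n-1)$-manifold, and let $(B_\pm,\alpha_\pm)$ be two closed contact balls of the same dimension. There is a constant $\kappa$ such that for every $N$ and all signs $e_1,\ldots,e_N$ there are embeddings $\psi_j\colon B_{e_j}\to E$ with disjoint images and $\psi_j^*\alpha_0=\kappa_j\alpha_{e_j}$, for functions $0<\kappa_j\leq\kappa$.
\end{lemma}
\begin{proof}
Let $P(R)=\{\rho\leq2\pi,\ \vert z\vert\leq1,\ \vert w\vert\leq R\}\subset\R^{2n-1}$. Fix $R$ so that its interior is overtwisted, and fix contact embeddings of $B_\pm$ into it.

The plane curve $\gamma(\rho)=(\cos\rho,\rho\sin\rho)$ makes one monotone turn around the origin for $\rho\in[0,2\pi]$. So for $0<\varepsilon\leq1$ the equation
$$
(\varepsilon\cos\hat\rho,\ \hat\rho\sin\hat\rho)=g(\rho)\,\gamma(\rho)
$$
defines a diffeomorphism $\rho\mapsto\hat\rho$ of $[0,2\pi]$ and a positive function $g$. We have $g\leq G$, where $G=\max\vert\gamma\vert/\min\vert\gamma\vert$ is independent of $\varepsilon$. Near zero $\hat\rho\tan\hat\rho=\varepsilon\rho\tan\rho$, so $\hat\rho/\rho$ and $g$ are smooth positive functions of $\rho^2$. The map
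$$
(\rho,\phi,z,w)\longmapsto(\hat\rho,\ \phi,\ \varepsilon z+z_0,\ \sqrt{g}\,w)
$$
is therefore a smooth embedding of $P(R)$, and it pulls $\alpha_{ot}$ back to $g\alpha_{ot}$. For $\varepsilon=1/(2N)$ and suitable values of $z_0$ we obtain $N$ disjoint embeddings into $P(\sqrt{G}R)$. Finally compose with a fixed contact embedding of $P(\sqrt{G}R)$ into $E$. The conformal factors of the fixed embeddings are bounded by compactness.
\end{proof}

\begin{lemma}\label{l:large}
If $(B,\alpha)$ is an overtwisted $(2n-1)$-manifold, then there is an $a>0$ such that $dt+e^s\alpha$ is overtwisted on $\R\times(s_0,s_0+a)\times B$ for every $s_0$.
\end{lemma}
\begin{proof}
Any disc has an area-preserving embedding into the half-plane $\{(p,t)\mid p>0\}$. The difference between two primitives of its area form can be absorbed by the Reeb flow of $\alpha_{ot}$ on $\R^{2n-1}$, which is complete. Thus every compact subset of $(\R^{2n+1},\alpha_{ot})$ embeds into $(\R^{2n-1}\times\{p>0\},\alpha_{ot}+p\,dt)$. Setting $p=e^{-s}$, we see that $dt+e^s\alpha_{ot}$ is overtwisted. An overtwisted disc lies over a ball in $\R^{2n-1}$, and this ball embeds into $B$. So $dt+e^s\alpha$ has an overtwisted disc in $\R\times\R\times B$, which we can move by the contactomorphisms $(t,s)\mapsto(e^bt,s+b)$.
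\end{proof}

\subsection{Liouville handles}

We use the following case of the theorem of Eliashberg and Murphy.
\begin{theorem}[\cite{EM}]\label{t:EM}
A connected almost symplectic cobordism of dimension at least four between non-empty closed overtwisted contact manifolds carries a Liouville form whose Liouville field points inwards along the negative boundary and outwards along the positive boundary.
\end{theorem}

The next statement is used in~\cite{BM}. For completeness we deduce it from Theorem~\ref{t:EM}.
\begin{lemma}\label{l:handle}
For $1\leq k\leq2n-1$ the handle $H=D^k\times D^{2n-k}$ carries a Liouville form whose Liouville field points inwards along $\partial D^k\times D^{2n-k}$ and outwards along $D^k\times\partial D^{2n-k}$.
\end{lemma}
\begin{proof}
For $k\leq n$ this is the Weinstein handle. For $k=2n-1$, apply Theorem~\ref{t:EM} to $S^{2n}$ with three balls removed, viewed as a cobordism from one sphere to two. Let $\lambda$ be the resulting form. Join the negative sphere to the positive ones by two disjoint arcs which are Liouville trajectories near their ends. Inserting turns around small circles, we make the integral of $\lambda$ over each arc $\gamma$ vanish. Then $\lambda-i_{\dot\gamma}d\lambda$ agrees along $\gamma$ with the differential of a function supported near the interior of $\gamma$. After subtracting these differentials from $\lambda$, both arcs are trajectories. Remove thin tubes around them that narrow along the flow, so that their walls become part of the negative boundary. The arcs are unknotted because $2n\geq4$, and so what remains is $H$.

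For $n<k<2n-1$, put $m=k-n+1\geq2$. Take the product of the $2m$-dimensional handle of index $2m-1$ with the Weinstein handle $D^{n-m}\times D^{n-m}$, and round corners.
\end{proof}

\section{Contact pairs and the removal of conical singularities}\label{s:cones}

In this section we show that on an expanding foliation certain singularities of leafwise Liouville forms can be removed. We begin with a model consisting of three cones in a row. The middle one can be smoothed with the help of either neighbor, and the two smoothings are homotopic.

Let $\omega_0$ be the standard symplectic form on $\R^{2n}=\R^2\times\R^{2n-2}$, with coordinates $(x,y,w)$. Choose a function $h(x)$ whose only zeros are simple zeros at $0,\pm1,\pm2$, such that $h'\leq1/2$, with equality near $0$ and near $\{\vert x\vert\geq2\}$. Then
$$
Z=h(x)\,\partial_x+(1-h'(x))\,y\,\partial_y+\tfrac12\,w\,\partial_w
$$
is a complete Liouville field. We write $Z^T$ for its flow, and $\lambda_0=i_Z\omega_0$. The sources of $Z$ are $0$ and $p_\pm=(\pm2,0,0)$. Let $I$ be the segment joining $p_-$ to $p_+$. The backward flow moves any compact set into any neighborhood of $I$, and all orbits outside $I$ are unbounded. Since $\vert h\vert\leq1/2$ on $[-2,2]$, the field $Z$ points outwards along all spheres of radius at least $3$ around the origin. If $\Sigma$ is the sphere of radius $3$, the flow therefore identifies $\R^{2n}\setminus I$ with $\R\times\Sigma$, and $\lambda_0$ with $e^r\lambda_0\vert_\Sigma$.

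Choose closed balls $E_0\subset\Sigma\cap\{\vert x\vert<1/2\}$ and $E_\pm\subset\Sigma\cap\{1<\pm x<5/2\}$. By Theorem~\ref{t:BEM} we can make $\lambda_0\vert_\Sigma$ overtwisted in the interior of each ball, preserving its almost contact class relative to the boundary of the ball. Let $\alpha^0$ be the result of doing so in $E_-$ and $E_+$, and $\alpha^1$ the result of doing so in $E_0$ as well. The form $\mu=e^r\alpha^1$ agrees with $\lambda_0$ near all points of $I$ other than the sources. Thus it is a Liouville form on $\R^{2n}\setminus\{0,p_\pm\}$, with Liouville field $Z$.

The regions $U_0=\{\vert x\vert<1\}$ and $U_\pm=\{\pm x>1\}$, with their sources removed, are swept out by small round spheres $S_0$ and $S_\pm$ around the sources. This identifies them with symplectizations $\R\times S_i$, on which $\mu=e^s\alpha_i$. Let $E\subset S_0$ be the ball corresponding to $E_0$ under the flow.

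Fix a path $\zeta_v$, $v\in[0,1]$, of almost contact structures from $\alpha^0$ to $\alpha^1$, supported in $E_0$. All paths are taken to be constant near their ends, and are extended to $v\in\R$ by their end values. Writing $\zeta_v=(a_v,\varpi_v)$ and $v=r/\ell$ for some $\ell>0$, we get a non-degenerate form
\begin{equation}\label{eq:Omega}
\Omega=e^r(dr\wedge a_v+\varpi_v) \ ,
\end{equation}
which extends to $\R^{2n}\setminus\{p_\pm\}$ and equals $\omega_0$ near $0$. For any form $\eta$ put $\eta^T=e^{-T}(Z^T)^*\eta$. Then $\mu^T=\mu$, and for large $T$ the form $\Omega^T$ differs from $d\mu$ only in a small neighborhood of $0$.

Consider the connected open sets $\Delta_\pm=\Sigma\cap\{-1/2<\pm x<5/2\}$, and the compact sets
$$
K_\pm=\{0\}\cup\big((-\infty,0]\times E_0\big)\cup\big([0,\ell]\times\overline{\Delta}_\pm\big) \ , \qquad K=K_-\cup K_+ \ .
$$
Note that $K\cap I=\{0\}$ and $K_\pm\subset\{\pm x>-1\}$.

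\begin{proposition}\label{p:model}
For large $\ell$ there is a family of Liouville forms $\mu_u$, $u\in[-1,1]$, on $\R^{2n}\setminus\{p_\pm\}$ such that $\mu_u=\lambda_0$ near $0$, $\mu_u=\mu$ outside $K$, and $\mu_{\pm1}=\mu$ outside $K_\pm$. The family $d\mu_u$ is homotopic to the constant family $\Omega$ through families of non-degenerate forms satisfying the corresponding conditions.
\end{proposition}
\begin{proof}
The path $\zeta_v$ is constant on an overtwisted ball in $E_\pm$. By Theorem~\ref{t:BEM}(3), applied with $A=\Sigma\setminus\Delta_\pm$, it is homotopic with fixed endpoints to a path of contact forms $\alpha_{\pm1,v}$. The homotopy is supported in $\Delta_\pm$ and fixes that ball. Since $E_-$ is disjoint from $\Delta_+$, both homotopies fix the ball in $E_-$. A second application of the theorem, now on $\Delta_-\cup\Delta_+$, gives a family of paths of contact forms $\alpha_{u,v}$ from $\alpha^0$ to $\alpha^1$, together with a homotopy to $\zeta_v$ extending the two given ones.

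The pairs $(\alpha_{u,v},dv)$ are generalized contact pairs on $[0,1]\times\Sigma$. By Lemma~\ref{l:pair} the forms $e^{\ell v}\alpha_{u,v}$ are Liouville for large $\ell$, and we put $\mu_u=e^r\alpha_{u,r/\ell}$. Then
$$
d\mu_u=e^r\big(dr\wedge(\alpha_{u,v}+\ell^{-1}\partial_v\alpha_{u,v})+d\alpha_{u,v}\big) \ .
$$
For the last claim, remove the term containing $\ell^{-1}$ by a linear homotopy, and then insert the homotopy from $\alpha_{u,v}$ to $\zeta_v$ into~\eqref{eq:Omega}.
\end{proof}

We fix $\ell$ from now on. The set $K$ misses all orbits through $\Sigma\cap\{\vert x\vert>5/2\}$. Hence there are closed balls $B_\pm\subset S_\pm$ such that $\R\times\Int B_\pm$ contains $K\cap U_\pm$, and $\Int B_\pm$ contains the point $I\cap S_\pm$. Moreover, there is a constant $m$ with
\begin{equation}\label{eq:levels}
s\leq m \ \textrm{ on } \ K\cap(\R\times E) \ , \qquad s\geq-m \ \textrm{ on } \ K\cap U_\pm \ .
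\end{equation}
Let $\kappa$ be the constant of Lemma~\ref{l:pack} for $\Int E$ and $B_\pm$. Both $m$ and $\kappa$ depend only on the model.

\begin{definition}\label{d:cone}
Let $C\subset M$ be a finite disjoint union of closed transversals of $\FF$. A leafwise Liouville form $\lambda$ on $M\setminus C$ is {\it conical} along $C$ if $C$ has a tubular neighborhood $C\times D$, with $D\subset U_0$ a ball around $0$ and $t$ a length parameter on $C$, in which $\FF=\ker dt$ and $\lambda=\mu\otimes\partial_t$. Its {\it formal class} is the homotopy class of the leafwise non-degenerate form on $M$ obtained from $d_\theta\lambda$ by replacing $d\mu$ with $\Omega^T$, for large $T$.
\end{definition}

\begin{proposition}\label{p:remove}
Let $\FF$ be expanding, and let $\lambda$ be conical along a transversal $C$ which meets every leaf. Then there is a leafwise Liouville form $\lambda'$ on all of $M$ such that $d_\theta\lambda'$ lies in the formal class of $\lambda$, and the contact structure defined by $\lambda'$ is overtwisted.
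\end{proposition}
\begin{proof}
By Lemma~\ref{l:exp} we can cover $C$ by the interiors of compact intervals $J_1,\ldots,J_N$ carrying holonomy embeddings $g_j\colon J_j\to C$ with
\begin{equation}\label{eq:gain}
g_j'>\kappa e^{2m} \ .
\end{equation}
We arrange an even number of intervals cyclically on each circle, so that only neighbors meet, and give them alternating signs $e_j$. Choose $u\colon C\to[-1,1]$ equal to $\mp1$ near every point which is not interior to an interval of sign $\pm$. Lemma~\ref{l:pack} provides embeddings $\psi_j\colon B_{e_j}\to E$, and one more embedding $\psi_0\colon B_+\to E$, all with disjoint images.

We first map the model into the leaves. Let $I_\pm$ be the segment from $0$ to $p_\pm$, without $p_\pm$. For $t\in C$ define $\Phi_t(p)=(t,p)\in C\times D$ for $p$ near $0$. If $t\in J_j$ and $e_j=\pm$, define $\Phi_t$ for $(s,b)\in\R\times B_\pm$ with $s\ll0$ by
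\begin{equation}\label{eq:end}
\Phi_t(s,b)=\big(g_j(t),\ s+\log g_j'(t)-\log\kappa_j(b),\ \psi_j(b)\big)\in C\times\R\times S_0 \ .
\end{equation}
Extend $\Phi_t$ over $I_\pm$, smoothly in $t$, as a leafwise path in the homotopy class defining $g_j$. Let $\nu$ be the parallel normal field along this path which equals $\partial_t$ at the start. At the other end $\nu=g_j'(t)\partial_t$. So in both regions where $\Phi_t$ is given by a formula we have $\Phi_t^*\lambda=\mu\otimes\nu$.

Near their ends the strips $J_j\times(I_{e_j}\setminus\{0\})$ are mapped injectively and disjointly into $M\setminus C$. Pairs of points of the strips lying in a common plaque form three-dimensional families, whereas the leaves have dimension at least four. After a leafwise perturbation away from the ends, the strips are therefore disjointly embedded in $M\setminus C$.

Arcs are isotropic, $Sp(2n-2,\R)$ is connected, and $J_j$ is contractible. Hence the relative parametric form of the isotropic neighborhood theorem extends $\Phi_t$ over a thin tube around the middle part of $I_\pm$, with image away from $C$, so that
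\begin{equation}\label{eq:sympl}
\Phi_t^*d_\theta\lambda=d\mu\otimes\nu \ .
\end{equation}
Now $\Phi(t,p)=\Phi_t(p)$ is a local diffeomorphism on each $J_j\times O_{e_j}$, where $O_\pm$ is the union of a ball around $0$, the thin tube, and an end $\{s<s_1\}\times\Int B_\pm$. For large $T$ we have $Z^{-T}(K_\pm)\subset O_\pm$.

By Proposition~\ref{p:model} and the choice of $u$, the form $\mu^T_{u(t)}-\mu$ is supported in the compact set
$$
\KK_T=\big(\operatorname{supp}(1-u)\times Z^{-T}(K_-)\big)\cup\big(\operatorname{supp}(1+u)\times Z^{-T}(K_+)\big) \ ,
$$
which lies in the interior of the domain of $\Phi$. We claim that $\Phi$ is injective on $\KK_T$ for large $T$. If not, there are pairs of distinct points with the same image for a sequence $T\to\infty$. We may assume that they converge to $(t,p)$ and $(t',p')$, with $p,p'\in I$. If the limit of the images is not on $C$, then both limit points lie on the open strips. They are then equal, contradicting the local injectivity of $\Phi$. Otherwise $p,p'\in\{0,p_\pm\}$, and eventually the explicit formulas apply to both points. The case $p=p'=0$ is impossible. So is the case $p,p'\in\{p_\pm\}$, since the $g_j$ are injective and the $\psi_j$ are disjoint embeddings. In the remaining case the common image lies in the cone over $E$. Computing its $s$-coordinate from the point near $0$, we find $s\leq m-T$ by~\eqref{eq:levels}. Computing it from the other point, we find by \eqref{eq:levels}, \eqref{eq:gain} and~\eqref{eq:end} that
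$$
s\geq-m-T+\log g_j'-\log\kappa>m-T \ .
$$
This contradiction proves the claim.

Thus $\Phi$ embeds a neighborhood of $\KK_T$, and we can define
$$
\lambda'=\lambda+\Phi_*\big((\mu^T_{u(t)}-\mu)\otimes\nu\big) \ .
$$
Near $C$ this equals $\lambda_0\otimes\partial_t$, so it is smooth on $M$. Outside $\Phi(\KK_T)$ it equals $\lambda$. On $\Phi(\KK_T)$ the form $d_\theta\lambda'$ corresponds to $d\mu^T_{u(t)}$ by~\eqref{eq:sympl}, and is non-degenerate. Transporting the homotopy of Proposition~\ref{p:model} in the same way shows that $d_\theta\lambda'$ is in the formal class of $\lambda$.

Finally, there is an $s_2$, independent of $T$, such that $\Phi(\KK_T)$ misses $C\times(m-T,s_2)\times\psi_0(B_+)$. On this set we may take $\tau+\varepsilon\lambda'=\varepsilon\,(d(t/\varepsilon)+e^s\alpha_0)$. By Lemma~\ref{l:large} this is overtwisted if $T$ is large and then $\varepsilon$ is small.
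\end{proof}

\section{Leafwise Morse functions and linear deformations}\label{s:main}

We now construct conical leafwise Liouville forms. The outline is that of Bertelson and Meigniez~\cite{BM}: one prescribes the form near the critical set of a function and on some solid tori, and puts contact structures on the level sets in between. We give the details needed for our hypotheses and for the cone of Definition~\ref{d:cone}. In this section $\FF$ is taut and expanding, and its leaves are oriented by a leafwise non-degenerate two-form $\omega$.

The solid tori come from the following analog of the suspension of a contactomorphism.
\begin{lemma}[\cite{BM}]\label{l:torus}
There is a generalized contact pair $(\lambda_1,dq)$ on $S^1\times D^{2n-1}$, where $q\in S^1$, such that $\lambda_1$ restricts to an overtwisted contact form on the boundary, and the kernel of $\lambda_1\wedge(d\lambda_1)^{n-1}$, oriented by $dq$, points inwards there.
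\end{lemma}
\begin{proof}
Choose a positive non-degenerate two-form on the solid torus, and near the boundary an inward vector field $X$ with $dq(X)=1$. Take an overtwisted contact form in the induced almost contact class on the boundary, cooriented by $X$, and pull it back to a collar along $X$. It is contact on the slices $\{q\}\times D^{2n-1}$ in this collar, and extends over the slices as an almost contact structure. After a homotopy, a neighborhood of the core circle is an overtwisted basis. Now apply Theorem~\ref{t:BEM}(3), and extend the resulting contact forms on the slices to a one-form agreeing with the given one near the boundary.
\end{proof}

If a leaf contains a loop with $\int\theta<0$, then the leaves whose closure contains it form an open set. By Lemma~\ref{l:exp} and compactness, there are finitely many such loops with the property that every leaf closure contains one of them. Replace them by disjoint embedded leafwise loops homotopic to high powers. By Sternberg's linearization theorem~\cite{St}, these have disjoint neighborhoods $[-1,1]\times S^1\times D^{2n-1}$ on which we may take
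$$
\tau=dz+cz\,dq \ , \qquad \theta=-c\,dq \ ,
$$
with $c$ as large as we like. By Lemma~\ref{l:pair} the pullback of $\lambda_1$ is leafwise Liouville. Its Liouville field $Z$ satisfies $dq(Z)>0$ and $dz(Z)=-cz\,dq(Z)$, so it points inwards along the entire boundary. We round the corners and call these neighborhoods {\it caps}. If $B\subset S^1\times S^{2n-2}$ is an overtwisted ball, then $[-1/2,1/2]\times B$ meets every leaf in the boundary of a cap, since these leaves spiral towards $\{z=0\}$. Thus the leafwise contact structure on this boundary has an overtwisted basis.

Let $W$ be the complement of the interiors of the caps. Every leaf of $\FF$ meets both $W$ and the interior of a cap. A function is {\it leafwise Morse} if it is Morse on each leaf. Its leafwise critical points then form transversals, along which the Hessian has a negative bundle. For the existence of such functions compare~\cite{FW,BM}; the moves used below are those of Cerf~\cite{Ce}.

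\begin{lemma}\label{l:morse}
There is a leafwise Morse function $f$ on $W$ which is constant on $\partial W$, has positive outward derivative along the leaves there, and has no critical points of index $2n$. It can be chosen so that the negative bundles of all critical circles of index at least $2$ are orientable.
\end{lemma}
\begin{proof}
Fix a leafwise metric. Given $p\in W$, choose an embedded closed ball in its leaf whose interior contains $p$ and meets the interior of a cap. Let $\rho\geq0$ be a defining function for the boundary of this ball, with a single critical point, located in the interior of the cap. For large $\Lambda$ the function $\exp(-\Lambda/\rho)$ is strictly subharmonic on the part of the open ball lying in $W$. The same holds on nearby plaques of a product neighborhood, so we can cut off in the transverse direction. A finite sum of such functions is strictly subharmonic along the leaves on $W$. We add a large multiple of $\exp(-\Lambda/\rho)$, where now $\rho$ is a collar coordinate increasing from $0$ towards $\partial W$. The outward derivative becomes positive, and we can make the function constant on $\partial W$ without creating critical points.

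After a small generic perturbation, $f$ has only non-degenerate leafwise critical points and finitely many births and deaths, and each Hessian has a positive eigenvalue. At a birth or death of indices $(k-1,k)$ we therefore have $k\leq2n-1$, and there are foliated coordinates $(t,x,y)\in\R\times\R\times\R^{2n-1}$ with
\begin{equation}\label{eq:cusp}
f=f_0(t)+x^3+b(t)x+Q(y) \ ,
\end{equation}
where $b$ has a simple zero and $Q$ is a non-degenerate quadratic form of index $k-1$. We shall make changes in the dependence on $x$, supported in very short $x$-intervals. These are $C^0$-small, so they can be cut off in $y$ without creating critical points with $y\neq0$.

We eliminate births and deaths by descending induction on $k$. Suppose there are none of indices $(k,k+1)$. The critical points of index $k$ then form circles, and arcs running from a birth to a death of indices $(k-1,k)$. If $k\geq2$, we first turn each circle into such an arc. To do so, write $f=f_0(t)-x^2+Q(y)$ near one of its points. For a short $t$-interval replace $-x^2$ by a family in which a minimum and a maximum are born, and the minimum then dies with the old maximum.

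For each arc, join the death to the birth by a positive transversal, following the $t$-axes of~\eqref{eq:cusp} near its ends. This is possible by tautness. Generically the transversal misses the annuli $[-1,1]\times S^1\times\{0\}$, so it can be pushed out of the caps radially, along the leaves. We may also assume it to be embedded, and disjoint from the critical set except at its ends. Along its interior $f$ is a leafwise submersion. Hence the coordinates~\eqref{eq:cusp} extend along it, with $b>0$ in the interior, provided that the framings of $T\FF\cap\ker df$ given by $y$ at the two ends define the same orientation. This can be arranged by changing the sign of one coordinate $y_i$ at one end. Now replace $x^3+b(t)x$, for small $\vert x\vert$, by a family with exactly one non-degenerate maximum and one non-degenerate minimum. This removes the birth and the death, and closes the arc to a circle.

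If $k\geq2$, then $Q$ is indefinite, and at one end we are still free to change the signs of one positive and one negative coordinate. This changes the orientability of the negative bundle of the new circle, so one of the two choices makes it orientable.
\end{proof}

\begin{proposition}\label{p:conical}
There is a leafwise Liouville form which is conical along a transversal $C$ meeting every leaf, and whose formal class contains $\omega$.
\end{proposition}
\begin{proof}
Take $f$ as in Lemma~\ref{l:morse}, and let $C$ be the union of the circles of index $0$. For any leaf $L$, the minimum of $f$ on $\overline{L}\cap W$ is attained away from $\partial W$, hence on $C$. Since $C$ is transverse, it meets $L$ itself.

Near a circle of index $k$ we have $\FF=\ker dt$ and $f=f_0(t)-\vert x\vert^2+\vert y\vert^2$, with $(x,y)\in\R^k\times\R^{2n-k}$. The monodromy of these coordinates is trivial, except that for $k=1$ it may change the signs of $x$ and $y_1$. Choose $\chi$ with $\chi=0$ on $[0,1]$, $\chi'>0$ on $(1,\infty)$, and $\chi(a)=a$ for large $a$. The function $-\chi(\vert x\vert^2)+\chi(\vert y\vert^2)$ is critical only on $H=D^k\times D^{2n-k}$. It differs from the quadratic form by a $C^1$-bounded function, so far from $H$ it can be joined to the quadratic form without new critical points. We insert a scaled-down copy of the result into $f$, and rescale the coordinates accordingly. We also write $H$ for the resulting tube around the circle, and take $\tau=dt$ near it.

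On the caps let $\lambda$ be the form constructed above. Near the tubes of index $k\geq1$ use Lemma~\ref{l:handle}. For $k=1$ we take the Weinstein handle in which $x$ is conjugate to $y_1$, which is invariant under the monodromy. Near the tubes of index $0$ use $\mu$, restricted to a small ball on which its Liouville field is radial. If $H'$ is a slightly enlarged copy of $H$, then the Liouville field satisfies $df(Z)>0$ near $H'\setminus H$. The same holds near $\partial W$. Extend $f$ over the caps so that it increases along $Z$ in a thin collar and is constant further inside. Caps and tubes retract to circles. So after a homotopy we may assume that $\omega=d_\theta\lambda$ near all of them, with $d\mu$ replaced by $\Omega^T$ near $C$.

Let $V$ be obtained from $W$ by removing the tubes $H$ of positive index, and the interiors of the tubes $H'$ of index $0$. Let $A\subset V$ be the union of the sets $H'\setminus H$ of positive index. The level sets of $f$ in the leaves form a foliation $\GG$ of $V$, of codimension two and tangent to $Y=\partial V$. The form $\omega$ induces a leafwise almost contact structure on $\GG$, which is given by the contact forms $\lambda$ near $A\cup Y$. We claim that it is homotopic, relative to $A\cup Y$, to a leafwise contact structure.

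The flow of $Z/df(Z)$ gives a collar of $Y$ on which $\GG$ and its contact structure are products. Thus all our data extend to the double of $V$ along $Y$. On $Y$ there is an overtwisted basis. For the caps we saw this above, and for the tubes of index $0$ it is provided by $C\times E$. Its product with $[-\delta,\delta]$ meets all the leaves in the bicollar $Y\times[-\delta,\delta]$. Next, no leaf in the complement of $A$ is confined to a small neighborhood of $A$. Indeed, both factors of $H$ have positive dimension, so from a point outside $H'$ we can increase $\vert x\vert$ and $\vert y\vert$, keeping $\chi(\vert y\vert^2)-\chi(\vert x\vert^2)$ constant, until one of them equals $2$. Therefore all remaining leaves meet a fixed compact subset of the complement of $A$, and so they meet finitely many small transverse two-discs. We choose these disjoint from $Y$, from the part of the basis already constructed, and, by general position, from each other. A homotopy of the almost contact structure near the discs completes the overtwisted basis.

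Theorem~\ref{t:BEM}(3) now gives a homotopy to a leafwise contact structure on the double, fixed near $A$ and on the basis. Its restriction to $Y$ is a path of leafwise almost contact structures with contact endpoints and a fixed overtwisted basis. By the same theorem, applied on $Y$, this path is homotopic with fixed endpoints to a path of leafwise contact structures. Inserting the latter into a collar of $Y$ in $V$ proves the claim.

We extend $\lambda$ to a leafwise one-form on $M\setminus C$ which defines these contact structures on $\GG$. Then $df\wedge\lambda\wedge(d\lambda)^{n-1}\geq0$ along $\FF$, and equality holds only where $\lambda$ is already Liouville. By Lemma~\ref{l:pair}, applied outside a small neighborhood of $C$, the form $e^{cf}\lambda$ is leafwise Liouville for large $c$. Near $C$ the factor $e^{cf}$ depends only on $t$, and is absorbed by a change of the parameter $t$. So $e^{cf}\lambda$ is conical.

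Up to a positive factor, $d_\theta(e^{cf}\lambda)$ equals $d_\theta\lambda+c\,df\wedge\lambda$. Near the caps and tubes this is non-degenerate for all $c\geq0$. Its restriction to $\GG$ does not depend on $c$, and is homotopic to that of $\omega$ relative to $A\cup Y$. Hence the formal class contains $\omega$.
\end{proof}

Combining Propositions~\ref{p:conical} and~\ref{p:remove} we obtain our main result:
\begin{theorem}\label{t:main}
Let $\FF=\ker\tau$ be a taut expanding foliation of a closed connected manifold of dimension $2n+1\geq5$. Every leafwise non-degenerate two-form is homotopic to $d_\theta\lambda$ for some linear deformation $\tau+\varepsilon\lambda$ of $\FF$ to overtwisted contact structures. In particular, $\FF$ has a linear deformation if and only if $T\FF$ admits a complex structure.
\end{theorem}

\section{Further applications}

\subsection{Taut foliations versus tight contact structures}

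In dimension three, contact structures close to a taut foliation are tight~\cite{ET}. To see how far this is from being true in higher dimensions, we use the following theorem of Meigniez.
\begin{theorem}[\cite{Me}]\label{t:Me}
On a compact connected manifold of dimension at least four, consider a cooriented Haefliger structure of codimension one and a nowhere zero vector field $X$. Assume that $X$ is tangent to the boundary, and that along the boundary the Haefliger structure is a foliation positively transverse to $X$. Then this foliation extends to a minimal foliation transverse to a vector field which is homotopic to $X$ relative to the boundary.
\end{theorem}

\begin{theorem}\label{t:ot}
On a closed connected manifold $M$ of dimension $2n+1\geq5$, every almost contact structure is homotopic to $(T\FF,d_\theta\lambda)$ for a minimal foliation $\FF$ and a leafwise Liouville form $\lambda$. Every overtwisted contact structure on $M$ is, up to isotopy, a linear deformation of a minimal foliation.
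\end{theorem}
\begin{proof}
Let $X$ be positively transverse to the given hyperplane field. After a homotopy, $X$ is the rotation field of the first factor on an embedded $S^1\times D^{2n}$. Let $G\subset D^{2n}$ be a regular neighborhood of a figure eight. Foliate $P=S^1\times G$ transversely to $X$ by suspending a homomorphism $\pi_1(G)\to PSL_2(\R)$ with dense image. The classifying space for cooriented smooth Haefliger structures of codimension one is $2$-connected~\cite{Th}, and $P$ has the homotopy type of a $2$-complex. So this foliation extends to a Haefliger structure on $M$. Applying Theorem~\ref{t:Me} to $M\setminus\Int P$, we extend it to a foliation $\FF$ in the given homotopy class of hyperplane fields.

Every leaf in $P$ meets $\partial P$, so $\FF$ is minimal. Every leaf of $\FF$ meets $P$, so $\FF$ is expanding by Example~\ref{ex:proj}. Both claims now follow from Theorem~\ref{t:main} and the uniqueness statement in Theorem~\ref{t:BEM}(1).
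\end{proof}

\subsection{Expanding versus non-expanding foliations}

If the holonomy contracts towards all the ends of a leaf, then a leafwise Liouville form grows towards these ends, and the leaf behaves like a symplectic filling. For four-dimensional leaves this can be detected by the monopole invariants of Kronheimer and Mrowka.

A complete almost K\"ahler four-manifold $(L,\omega,g)$ is {\it asymptotically flat} if there is a positive function $\sigma$ tending to infinity with the following properties; see~\cite[Condition~3.1]{KM} and~\cite[Section~2.1]{MR}. The injectivity radius at $p$ is at least a fixed multiple of $\sigma(p)$. On the ball of this radius $\sigma$ is comparable to $\sigma(p)$, and the rescaled structure $\sigma(p)^{-2}(\omega,g)$ has bounded geometry to all orders, uniformly in $p$. Finally, $e^{-\varepsilon\sigma}$ is integrable for all $\varepsilon>0$. We quote the following from~\cite[Sections~3 and~4]{KM}.

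\begin{theorem}[\cite{KM}]\label{t:KM}
On a connected asymptotically flat almost K\"ahler four-manifold there is a monopole invariant for $\mathrm{Spin}^c$-structures identified outside a compact set with the canonical one, $\mathfrak{s}_\omega$. Up to sign it is preserved by compactly supported diffeomorphisms. Its value on $\mathfrak{s}_\omega$ is $\pm1$, and any other $\mathfrak{s}$ with non-zero invariant satisfies $[\omega]\cup(\mathfrak{s}-\mathfrak{s}_\omega)\neq0$.
\end{theorem}

\begin{proposition}\label{p:obstruction}
Let $\FF$ be a codimension one foliation of a closed five-manifold. Suppose that a leaf $L$ contains an embedded two-sphere of self-intersection $\pm1$, and carries a non-zero parallel normal field $\nu$ which is square integrable. Then $\FF$ has no linear deformation.
\end{proposition}
\begin{proof}
Suppose that $\tau+\varepsilon\lambda$ is a linear deformation. We may assume $\tau(\nu)>0$, and we put $\sigma=\tau(\nu)^{-1/2}$. On $L$ we have $d\log\sigma=-\theta/2$, so that $\omega=\sigma^2d_\theta\lambda=d(\sigma^2\lambda)$ is an exact symplectic form. In particular $L$ is not compact. Choose a leafwise metric $g_0$ on $M$ compatible with $d_\theta\lambda$, and let $g=\sigma^2g_0$. Since $M$ is compact, $(L,g_0)$ has bounded geometry, and $d_\theta\lambda$ and $d\log\sigma$ are bounded with all their derivatives. The function $\sigma^{-4}$ is integrable with respect to $g_0$, so $\sigma$ tends to infinity. Moreover $e^{-\varepsilon\sigma}\sigma^4$ is bounded by a multiple of $\sigma^{-4}$. Thus $(L,\omega,g)$ is asymptotically flat.

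As $\omega$ is exact, Theorem~\ref{t:KM} shows that every compactly supported diffeomorphism of $L$ preserves $\mathfrak{s}_\omega$. But the given sphere $S$ splits off a summand $\pm\mathbb{C}P^2$, and complex conjugation on this summand yields such a diffeomorphism sending $[S]$ to $-[S]$. This is a contradiction, because $c_1(\mathfrak{s}_\omega)$ is odd on $[S]$.
\end{proof}

For projective circle bundles this obstruction is exactly complementary to Theorem~\ref{t:main}.
\begin{theorem}\label{t:sharp}
Let $X$ be a closed connected almost complex four-manifold containing a smoothly embedded sphere of self-intersection $\pm1$. Let $\FF$ be the suspension of a homomorphism $\pi_1(X)\to PSL_2(\R)$ with non-elementary image $\Gamma$. The following are equivalent:
\begin{enumerate}
\item $\FF$ has a linear deformation,
\item $\FF$ is expanding,
\item $\Gamma$ is dense or a cocompact lattice.
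\end{enumerate}
\end{theorem}
\begin{proof}
By Example~\ref{ex:proj}, (3) implies (2). Since $\FF$ is taut and $T\FF$ is the pullback of $TX$, Theorem~\ref{t:main} shows that (2) implies (1).

Suppose that (3) fails. A non-elementary subgroup is discrete or dense, so $\Gamma$ is a finitely generated Fuchsian group which is not cocompact. It therefore has an ordinary point or a parabolic fixed point $x\in S^1$. In both cases the stabilizer $\Gamma_x$ has derivative $1$ at $x$, and there is a horodisc $\{P(\cdot,x)>a\}$ whose translates under $\Gamma/\Gamma_x$ are disjoint. The translate by $g$ has Euclidean radius $\vert g'(x)\vert/(a+\vert g'(x)\vert)$. Comparing areas we obtain
$$
\sum_{g\in\Gamma/\Gamma_x}\vert g'(x)\vert^2<\infty \ .
$$
So the leaf through $x$ has a non-zero square integrable parallel normal field. This leaf covers $X$ and contains a lift of the sphere. By Proposition~\ref{p:obstruction}, (1) fails.
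\end{proof}

\begin{example}
Let $X$ be the blowup at one point of a ruled surface over a curve of genus two. Its fundamental group surjects onto the free group of rank two, and hence onto the level two congruence subgroup of $PSL_2(\mathbb{Z})$. The suspension is a minimal foliation with complex leaves and with non-trivial linear holonomy, but it has no linear deformation. Thus the criterion of Eliashberg and Thurston does not extend to dimension five. On the other hand, if a parabolic generator is perturbed to an elliptic element of infinite order, then the image becomes dense, and a linear deformation exists.
\end{example}

\bigskip

\end{document}
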